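# Alloy solidification with surface tension: weak–strong uniqueness of admissible solutions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the solidification of a multi-component alloy under the Gibbs–Thomson law, without kinetic undercooling and without symmetry. The model contains the two-phase Stefan problem with surface tension, whose weak solutions can differ from a smooth solution with the same data. We call a weak solution admissible if its jumps cross no energy barrier, and we show that admissible solutions exist globally for all finite-energy data in every dimension. In dimensions $2\le d\le7$ we prove that they coincide with the classical solution for as long as it exists, with a stability estimate. Any other weak solution can leave the classical one only by a jump of definite size.

## 1. Introduction

Melting and freezing have been described by free boundary problems since the work of Lamé and Clapeyron and of Stefan. We refer to [Vis] for the history and for the extension to alloys, where solutes diffuse along with heat. On the scale of a growing crystal, the curvature of the front shifts the equilibrium between the phases. This Gibbs–Thomson effect is a basic ingredient of the theory of solidification patterns (see [Lan]).

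We work on the torus $\mathbb T=(\mathbb R/L\mathbb Z)^d$, $d\ge2$. The unknowns are the indicator $\chi(t)$ of the liquid region, with boundary $\Sigma_t$, and a continuous field $u(t,\cdot):\mathbb T\to\mathbb R^m$. They solve

$$\partial_tu=A\Delta u\quad\text{off }\Sigma_t,\tag{1.1}$$
$$\ell\cdot u=H\quad\text{on }\Sigma_t,\tag{1.2}$$
$$V\ell=A[\partial_\nu u]\quad\text{on }\Sigma_t.\tag{1.3}$$

Here $\nu$ is the outer normal of the liquid, $H=\operatorname{div}\nu$, $V$ is the normal velocity, and $[\cdot]$ is the outer value minus the inner one. The matrix $A=\operatorname{diag}(\kappa_1,\dots,\kappa_m)$ contains the diffusivities. The vector $\ell$ contains the latent heat and the concentration gaps between the phases. Units are chosen so that $|\ell|=1$ and $\kappa_i\ge1$. For $m=1$ this is the Stefan problem with surface tension. For $m\ge2$ the additional components are chemical potentials of solutes.

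Most rigorous work concerns $m=1$. Classical solutions exist for short times [EPS] and can break down [Mei]. Luckhaus [Luc] constructed global weak solutions (see also [AW], [RS]) and observed that they are not unique. Röger [Rög] obtained varifold solutions by local rather than global minimization, and showed in a particular situation that they behave more realistically. Under radial symmetry, Nadtochiy and Shkolnikov [NS] restricted the sizes of the jumps and built global solutions by compactness in the M1 topology. A uniqueness theorem for radial solutions followed in [GNS1]. Without symmetry, well-posedness is described as open in [GNS2].

For the quasi-static Mullins–Sekerka flow, Fischer, Hensel, Laux and Simon [FHLS] proved weak–strong uniqueness in dimensions two and three; see also [FJM]. To our knowledge, no class of weak solutions of (1.1)–(1.3) was known that exists globally and must agree with classical solutions, even for $m=1$. This paper provides one.

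We write $\|\cdot\|_\beta$ for $L^\beta$ norms, $\|\cdot\|=\|\cdot\|_2$, $S_t=e^{tA\Delta}$ and $\mathcal D(u)=\sum_i\kappa_i\|\nabla u_i\|^2$. Let $\mathcal X=BV(\mathbb T;\{0,1\})$, with the $L^1$ metric, and let $P$ be the perimeter. The energy of a phase $\chi$ at enthalpy $e=u+\ell\chi$ is
$$F(e,\chi)=\tfrac12\|e-\ell\chi\|^2+P(\chi).$$

An integral $(d-1)$-varifold is identified with its weight $\mu=\theta\,\mathcal H^{d-1}|_M$, and we put $\Theta(\mu)=\sup_{x,\,r\le L/4}r^{1-d}\mu(B_r(x))$. For a scalar $v\in H^1$ and $\chi\in\mathcal X$, we call $(v,\chi,\mu)$ a *Gibbs–Thomson triple* if $\mu$ is an integral varifold, $\mu\ge|\nabla\chi|$, $\Theta(\mu)<\infty$, and
$$\int\operatorname{div}_MX\,d\mu=\int\chi\operatorname{div}(vX)\,dx,\qquad X\in C^1(\mathbb T;\mathbb R^d).\tag{1.4}$$

A *weak solution* with data $(u_0,\chi_0)\in L^2\times\mathcal X$ consists of:

- a weakly continuous $e:[0,\infty)\to L^2$ with $e(0)=u_0+\ell\chi_0$;
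- a measurable $\chi:J\to\mathcal X$ and varifolds $\mu_t$, $t\in J$, where $J\subset(0,\infty)$ has full measure;
- a left-continuous $E:[0,\infty)\to[0,\infty)$ with $E(0)=F(e(0),\chi_0)$.

With $u=e-\ell\chi$, we require:

- **(W1)** $\nabla u\in L^2((0,\infty)\times\mathbb T)$, and $\partial_te=A\Delta u$ in distributions.
- **(W2)** For $t\in J$, $(\ell\cdot u(t),\chi(t),\mu_t)$ is a Gibbs–Thomson triple, $u(t)\in H^1$, and $E(t)=\frac12\|u(t)\|^2+\mu_t(\mathbb T)$.
- **(W3)** $t\mapsto E(t)+\int_0^t\mathcal D(u)\,ds$ is non-increasing.

These conditions do not imply weak–strong uniqueness. The slab $\bar\chi=\mathbf 1_{\{0<x_1<b\}}$ with $b<\min(L,4)$ and $\bar u=0$ is a stationary classical solution. At any time $t_0$ we may erase it and continue with $\chi=0$, $\mu_t=0$, $u=S_{t-t_0}(\ell\bar\chi)$. The enthalpy stays continuous and the energy drops from $2L^{d-1}$ to $bL^{d-1}/2$, so (W1)–(W3) hold.

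To exclude such jumps, let $\mathcal C_t$ be the set of $L^1$ cluster points of $\chi(s)$ as $s\to t$ in $J$, together with $\chi_0$ if $t=0$. By lower semicontinuity, $\mathcal C_t$ is contained in the compact set
$$\mathcal S_t=\{\chi'\in\mathcal X:\ F(e(t),\chi')\le E(t)\}.$$
We call a weak solution *admissible* if, for every $t\ge0$, the set $\mathcal C_t$ lies in a single connected component of $\mathcal S_t$. Thus jumps are allowed, but they cannot cross an energy barrier.

**Assumption 1.1.** The pair $(\bar u,\bar\chi)$ solves (1.1)–(1.3) on $[0,T]$. Its interfaces $\Sigma_t$ are closed hypersurfaces, possibly disconnected, that depend smoothly on $t\in[0,T]$. The field $\bar u$ is continuous, and it is smooth up to the boundary in each phase. We set $\bar e=\bar u+\ell\bar\chi$.

**Theorem 1.2.**

(a) *For every $d\ge2$ and all $(u_0,\chi_0)\in L^2\times\mathcal X$ there is an admissible solution.*

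*Now let $2\le d\le7$ and let Assumption 1.1 hold.*

(b) *Every admissible solution with data $(\bar u(0),\bar\chi(0))$ satisfies $u=\bar u$, $\chi=\bar\chi$ and $\mu_t=|\nabla\bar\chi(t)|$ on $J\cap(0,T)$.*

(c) *For every $N$ there are $\delta,C>0$ with the following property. If $\|u_0\|_\infty\le N$ and*
$$\|u_0-\bar u(0)\|+\|\chi_0-\bar\chi(0)\|_1+|P(\chi_0)-P(\bar\chi(0))|\le\delta,$$
*then every admissible solution with data $(u_0,\chi_0)$ satisfies*
$$\sup_{t\le T}\|e-\bar e\|_{H^{-1}}^2+\int_0^T\big(\|u-\bar u\|^2+\|\chi-\bar\chi\|_1^2\big)dt\le C\big(\|e(0)-\bar e(0)\|_{H^{-1}}^2+|R_0|^{3/2}\big),$$
*where $R_0=\frac12\|u_0-\bar u(0)\|^2+P(\chi_0)-P(\bar\chi(0))-\int\ell\cdot\bar u(0)\,(\chi_0-\bar\chi(0))$.*

(d) *There is $\delta_0>0$, depending only on the classical solution, with the following property. Any weak solution with data $(\bar u(0),\bar\chi(0))$ either satisfies the conclusion of (b), or does so up to a time $t_*<T$ at which $\mathcal C_{t_*}$ contains both $\bar\chi(t_*)$ and a phase at distance greater than $\delta_0$ from it.*

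(e) *For the data $(\bar u(0),\bar\chi(0))$, the scheme of Definition 2.1 satisfies $\sup_{t\le T}\big(\|e^\tau-\bar e\|_{H^{-1}}+\|\chi^\tau-\bar\chi\|_1\big)\to0$ as $\tau\downarrow0$.*

**Remark 1.3.**

(a) Suppose that $\bar\chi(t)$ is the only minimizer of $F(\bar e(t),\cdot)$ for each $t<T$. Then part (d) gives uniqueness among all weak solutions.

(b) The restriction $d\le7$ enters only through the embedding $H^1(\Sigma_t)\subset L^3(\Sigma_t)$.

(c) We do not claim uniqueness after the classical solution ceases to exist. As in [Rög], $\mu_t$ may then exceed $|\nabla\chi(t)|$.

(d) Our enthalpy is weakly continuous across jumps. The jump rule therefore differs from that of [NS], where the temperature in the swept region is reset.

The main difficulty in the uniqueness proof is that $\nabla u$ and $\nabla\bar u$ jump across different surfaces. As a result, the relative energy inequality has an error that is linear in the distance between the interfaces. The $H^{-1}$ estimate for $e-\bar e$ does not close either, since it needs a small multiple of $\|\nabla(u-\bar u)\|^2$. We show that the two estimates close together when the relative energy is raised to the power $3/2$.

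Several other ingredients are borrowed. The separation of $u$ from $\chi$ in the compactness argument goes back to [Luc], and local minimization in this setting to [Rög]. The curvature bound via monotonicity and a trace inequality follows Schätzle [Sch]. Splitting times by the size of the dissipation, and applying Allard's theorem at the good ones, comes from [FHLS]. The penalization in Subsection 4.2 is that of [CL] and [AFM]. Limits of completed graphs are used in [NS] and [ARS], and an accessibility condition on jumps appears in [Lar].

Section 2 introduces a splitting scheme, and Section 3 shows that its limit points are admissible solutions. Section 4 compares weak and classical solutions.

## 2. Splitting scheme: definition and a priori bounds

The scheme alternates heat flow at fixed phase with descent of the phase at fixed enthalpy. For $\tau>0$ put
$$F_\tau(e,\chi)=\tfrac12\|e-S_\tau(\ell\chi)\|^2+P(\chi).$$
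A *$\tau$-chain* is a finite sequence in $\mathcal X$ whose consecutive members are at distance less than $\tau$.

**Definition 2.1.** Set $e^0=u_0+S_\tau(\ell\chi_0)$ and $\chi^{-1}=\chi_0$. Given $e^n$ and $\chi^{n-1}$, let $\mathcal K^n$ be the set of phases joined to $\chi^{n-1}$ by a $\tau$-chain inside
$$\{\chi:\ F_\tau(e^n,\chi)\le F_\tau(e^n,\chi^{n-1})\}.\tag{2.1}$$
Choose a minimizer $\chi^n$ of $F_\tau(e^n,\cdot)$ on $\mathcal K^n$, and fix one such chain from $\chi^{n-1}$ to $\chi^n$. Put
$$u^n=e^n-S_\tau(\ell\chi^n),\qquad e^{n+1}=S_\tau u^n+S_\tau(\ell\chi^n).$$
For $t\in[n\tau,(n+1)\tau)$ define
$$\chi^\tau=\chi^n,\quad u^\tau=S_{t-n\tau}u^n,\quad v^\tau=S_\tau u^n,\quad e^\tau=u^\tau+S_\tau(\ell\chi^n),\quad E^\tau=\tfrac12\|u^\tau\|^2+P(\chi^\tau).$$

Throughout, $p=2d-2$ and $E_0=\frac12\|u_0\|^2+P(\chi_0)$.

**Proposition 2.2.** *The scheme is well defined and has the following properties.*

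(a) *$e^\tau$ is continuous in $L^2$ and $\partial_te^\tau=A\Delta u^\tau$. The function $E^\tau(t)+\int_0^t\mathcal D(u^\tau)$ is non-increasing and at most $E_0$.*

(b) *$(\ell\cdot v^\tau,\chi^\tau,|\nabla\chi^\tau|)$ is a Gibbs–Thomson triple at every time. Moreover, $\|v^\tau\|_{H^1}+\|v^\tau\|_p\le C(\|u^\tau\|_{H^1}+\|u^\tau\|_p)$ and $\|v^\tau-u^\tau\|\le C\sqrt\tau\,\|\nabla u^\tau\|$.*

(c) *$\sup_\tau\int_s^{s'}\|u^\tau\|_p^p\,dt<\infty$ for $0<s<s'<\infty$.*

We use five classical facts here and below. In them, $\mu$ is an integral varifold with generalized mean curvature $H_\mu$, and $\omega$ is the volume of the unit ball of $\mathbb R^{d-1}$.

- **(F1)** Monotonicity [Sim, 17.7]. If $H_\mu\in L^d(\mu)$ and $0<s<r\le L/4$, then
$$\big(s^{1-d}\mu(B_s(x))\big)^{1/d}\le\big(r^{1-d}\mu(B_r(x))\big)^{1/d}+r^{1/d}\|H_\mu\|_{L^d(\mu)}.$$
- **(F2)** Allard's compactness theorem [Sim, 42.7–42.8]. Integral varifolds with bounded masses and bounded $\|H_\mu\|_{L^1(\mu)}$ subconverge, as varifolds, to an integral varifold.
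- **(F3)** Allard's regularity theorem [Sim, 24.2]. There are $\eta_0,\gamma>0$ such that the following holds. Suppose $x\in\operatorname{spt}\mu$, $\mu(B_r(x))\le(1+\eta_0)\omega r^{d-1}$ and $r^{1/d}\|H_\mu\|_{L^d(\mu)}\le\eta_0$. Then $\operatorname{spt}\mu\cap B_{\gamma r}(x)$ is a $C^{1,1/d}$ graph, with a dimensional bound on its scale-invariant norm.
- **(F4)** Trace inequality [MZ]. For $\varphi\in C^1(\mathbb T)$ we have $\int|\varphi|\,d\mu\le C\,\Theta(\mu)\|\varphi\|_{W^{1,1}}$.
- **(F5)** Maximal regularity [LSU, Ch. IV]. If $f\in L^\infty$, $g(0)\in L^2$ and $\partial_tg=A\Delta(g-f)$, then $\|g-S_tg(0)\|_{L^\beta((0,s)\times\mathbb T)}\le C(\beta,s)\|f\|_\infty$ for $2\le\beta<\infty$.

The next lemma turns the bounds of Proposition 2.2 into geometric information.

**Lemma 2.3.** *If $(v,\chi,\mu)$ is a Gibbs–Thomson triple and $\mu(\mathbb T)+\|v\|_{H^1}+\|v\|_p\le N$, then $\Theta(\mu)+\|H_\mu\|_{L^d(\mu)}\le C(N)$.*

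**Proof.** Let $v_j$ be mollifications of $v$, and write $\Theta=\Theta(\mu)$. By (F4) and the Cauchy–Schwarz inequality,
$$\int|v_j|^d\,d\mu\le C\Theta\big(\|v\|_d^d+\|v\|_p^{d-1}\|\nabla v\|\big)\le C(N)\Theta.$$
Since $|\nabla\chi|\le\mu$, we have $|\int\chi\operatorname{div}(v_jX)|\le\int|v_j||X|\,d\mu$. Hölder's inequality, the limit $j\to\infty$ and (1.4) give $\|H_\mu\|_{L^d(\mu)}^d\le C(N)\Theta$. By (F1), for every $r\le L/4$,
$$\Theta\le2^d\big(r^{1-d}N+r\,C(N)\,\Theta\big).$$
As $\Theta<\infty$, a small $r$ absorbs the last term. ∎

**Proof of Proposition 2.2.** The set (2.1) is compact. Its $\tau$-chain classes are relatively open, hence closed. So $\mathcal K^n$ is compact and the minimizer $\chi^n$ exists.

(a) On each time step $u^\tau$ solves the heat equation and $\chi^\tau$ is constant. At the grid times $e^\tau$ is continuous, and
$$E^\tau(n\tau)=F_\tau(e^n,\chi^n)\le F_\tau(e^n,\chi^{n-1})=E^\tau(n\tau-),$$
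where $E^\tau(0-):=E_0$. This proves (a).

(b) A phase within distance $\tau$ of $\chi^n$ and with lower energy would belong to $\mathcal K^n$. Hence $\chi^n$ is an $L^1$ local minimizer of $F_\tau(e^n,\cdot)$. Let $\chi_\lambda$ be its image under $\mathrm{id}+\lambda X$. The kernel of $S_\tau$ is smooth and $\|\chi_\lambda-\chi^n\|_1=O(\lambda)$, so
$$F_\tau(e^n,\chi_\lambda)-F_\tau(e^n,\chi^n)=P(\chi_\lambda)-P(\chi^n)-\int(\chi_\lambda-\chi^n)\,\ell\cdot S_\tau u^n+O(\lambda^2).$$
Differentiating at $\lambda=0$ gives (1.4) with the smooth function $v=\ell\cdot S_\tau u^n$. In particular the mean curvature is bounded, so $\Theta<\infty$ by (F1). The norm bounds follow from $v^\tau(t)=S_{(n+1)\tau-t}\,u^\tau(t)$.

(c) Apply (F5) with $g=e^\tau$ and $f=S_\tau(\ell\chi^\tau)$. Then use $\|S_te^0\|_p\le C(s)\|e^0\|$ for $t\ge s$. ∎

## 3. Limit points as admissible solutions

Let $\mathcal G^\tau$ be the set of pairs $(n\tau,\chi')$ with $\chi'$ on the $n$-th chain of Definition 2.1. It is a subset of $[0,\infty)\times\mathcal X_0$, where $\mathcal X_0=\{P\le E_0\}$ is compact.

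Take any $\tau_k\downarrow0$, and from now on write the superscript $k$ for $\tau_k$. By Proposition 2.2(a), $e^k$ is bounded in $L^\infty L^2$ and $\partial_te^k$ is bounded in $L^2H^{-1}$. After passing to a subsequence we have:

- $e^k\to e$ in $H^{-1}$, locally uniformly in time. Hence $e^k(t_k)\rightharpoonup e(t)$ in $L^2$ whenever $t_k\to t$.
- $E^k\to\hat E$ pointwise, by Helly's theorem. We put $E(0)=E_0$ and $E(t)=\hat E(t-)$ for $t>0$.
- $\mathcal G^k\to\mathcal G$ in the sense of Kuratowski. That is, $\mathcal G$ is closed, each of its points is a limit of points of $\mathcal G^k$, and it contains all subsequential limits of such points.

Write $\mathcal G_t=\{\chi':(t,\chi')\in\mathcal G\}$. The following proposition contains Theorem 1.2(a).

**Proposition 3.1.** *The pair $(e,E)$ is part of a weak solution with data $(u_0,\chi_0)$. For every $t\ge0$, the set $\mathcal G_t$ is connected and $\mathcal C_t\subset\mathcal G_t\subset\mathcal S_t$. In particular, the solution is admissible.*

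We first identify the phase and the interface.

**Lemma 3.2.** *There are $J$, $\chi$ and $\mu_t$ for which (W1)–(W3) hold, and $\chi(t)\in\mathcal G_t$ for $t\in J$.*

**Proof. Step 1.** Put $b_k(t)=\|u^k(t)\|_{H^1}+\|u^k(t)\|_p$. By Proposition 2.2, $b_k$ is bounded in $L^2_{\rm loc}(0,\infty)$. Let $J$ be the set of continuity points $t>0$ of $\hat E$ at which $\liminf_kb_k(t)<\infty$. It has full measure by Fatou's lemma.

For $t\in J$, let $\mathcal L(t)\ne\emptyset$ be the set of $L^1$ limits of $\chi^k(t)$ along subsequences on which $b_k(t)$ is bounded. Along a subsequence with limit $\chi'$, we have $u^k(t)\to e(t)-\ell\chi'$ weakly in $H^1$ and strongly in $L^2$. Two elements of $\mathcal L(t)$ therefore differ by an integer-valued $H^1$ function, which must be constant. So $\mathcal L(t)$ is either a single point or the pair of constants $\{0,1\}$.

Let $\chi(t)$ be the smallest element of $\mathcal L(t)$. Clearly $\chi(t)\in\mathcal G_t$. The map $\chi$ is measurable because, for continuous $\varphi\ge0$,
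$$\int\chi(t)\varphi=\inf_{M\in\mathbb N}\ \liminf_k\Big(\int\chi^k(t)\varphi+\infty\cdot\mathbf 1_{\{b_k(t)>M\}}\Big).$$

**Step 2.** Let $\Pi$ denote subtraction of the mean. It is constant on $\mathcal L(t)$. Hence, for $t\in J$ and each $M$,
$$\mathbf 1_{\{b_k(t)\le M\}}\,\|\Pi(\chi^k(t)-\chi(t))\|\to0.$$
On compact subsets of $(0,\infty)$ the set $\{b_k>M\}$ has measure $O(M^{-2})$, uniformly in $k$. Thus $\Pi\chi^k\to\Pi\chi$ in $L^2_{\rm loc}$ of space-time.

It follows that $\nabla u^k\to\nabla u$ in distributions, where $u=e-\ell\chi$. By Proposition 2.2(a) the convergence also holds weakly in $L^2$. Passing to the limit in that proposition gives (W1) and (W3).

**Step 3.** Fix $t\in J$ and a subsequence with $b_k(t)$ bounded and $\chi^k(t)\to\chi(t)$. By Proposition 2.2(b), $v^k(t)\rightharpoonup u(t)$ in $H^1$. By Lemma 2.3 and (F2), the varifolds $|\nabla\chi^k(t)|$ subconverge to an integral varifold $\mu_t$ with $\Theta(\mu_t)<\infty$. Lower semicontinuity gives $\mu_t\ge|\nabla\chi(t)|$.

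The identity (1.4) passes to the limit, since $\chi^k(t)$ converges strongly in $L^2$. The total masses and the norms $\|u^k(t)\|$ converge too, so $E(t)=\frac12\|u(t)\|^2+\mu_t(\mathbb T)$. This is (W2). ∎

**Proof of Proposition 3.1.** The set $\mathcal G$ is closed, and it contains $(0,\chi_0)$ and the graph of $\chi$. Hence $\mathcal C_t\subset\mathcal G_t$.

Let $(t_k,\chi_k')\in\mathcal G^k$ converge to $(t,\chi')$. By construction,
$$F_{\tau_k}(e^k(t_k),\chi_k')\le E^k(t_k-).$$
The right side is at most $E_0$. For fixed $s<t$ it is eventually at most $E^k(s)$. Lower semicontinuity, followed by $s\uparrow t$ when $t>0$, gives $F(e(t),\chi')\le E(t)$. Thus $\mathcal G_t\subset\mathcal S_t$.

Finally, take two points of $\mathcal G_t$ and approximate them by points of $\mathcal G^k$. Concatenating the chains between these points gives a $\tau_k$-chain in $\mathcal X_0$, all of whose time labels tend to $t$. A subsequence of these chains converges in the Hausdorff metric. The limit lies in $\mathcal G_t$ and contains both points. It is connected because the step sizes tend to zero. ∎

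## 4. Admissible solutions near a classical solution

Assumption 1.1 and $d\le7$ are now in force. Constants $c,C>0$ depend only on the classical solution and the parameters of the model, unless indicated otherwise. They are uniform in $t\in[0,T]$. We use the equivalent $H^{-1}$ norm
$$\|\varepsilon\|_{-1}^2=\int\varepsilon\cdot A^{-1}(1-\Delta)^{-1}\varepsilon,$$
and we put
$$\Phi_t(\chi)=P(\chi)-P(\bar\chi(t))-\int\ell\cdot\bar u(t)\,(\chi-\bar\chi(t)).$$

### 4.1. Preliminary results

Choose $r_0>0$ such that $(y,z)\mapsto y+z\nu(y)$ is a diffeomorphism from $\Sigma_t\times(-r_0,r_0)$ onto its image, with Jacobian $j(y,z)=\det(I+z\nabla\nu)\in[\frac12,2]$. For small $h\in C^1(\Sigma_t)$, let $\chi_h$ be the phase obtained from $\bar\chi(t)$ by moving its boundary to $\{z=h(y)\}$. Norms and gradients of $h$ are taken on $\Sigma_t$. From here on, $H$ and $V$ refer to $\Sigma_t$.

**Lemma 4.1.** *For all $N,\sigma>0$ there is $\delta>0$ with the following property. Let $\chi\in\mathcal X$, and let $\mu\ge|\nabla\chi|$ be an integral varifold such that, for some $t\in[0,T]$,*
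$$\|H_\mu\|_{L^d(\mu)}\le N,\qquad\mu(\mathbb T)\le P(\bar\chi(t))+\delta,\qquad\|\chi-\bar\chi(t)\|_1\le\delta.$$
*Then $\chi=\chi_h$ and $\mu=|\nabla\chi_h|$ for some $h$ with $\|h\|_{C^1}\le\sigma$.*

**Proof.** Suppose that $(t_k,\chi_k,\mu_k)$ are counterexamples with $\delta=1/k$ and $t_k\to t$. Any weak limit of $\mu_k$ dominates $|\nabla\bar\chi(t)|$ and has no more mass. Hence $\mu_k\to\mathcal H^{d-1}|_{\Sigma_t}$.

By (F1), $\mu_k(B_r(x))\ge cr^{d-1}$ for $x\in\Gamma_k:=\operatorname{spt}\mu_k$ and small $r$. So $\Gamma_k\to\Sigma_t$ in the Hausdorff metric. For a small fixed $r$ and large $k$, the hypotheses of (F3) then hold at every $x\in\Gamma_k$. Also, (F1) shows that the multiplicity is less than $2$, and hence equal to $1$.

Thus the $\Gamma_k$ are closed hypersurfaces with uniform $C^{1,1/d}$ bounds, and their tangent planes approach those of $\Sigma_t$. The projection $\Gamma_k\to\Sigma_{t_k}$ is therefore a covering. It has one sheet, because the masses converge. So $\Gamma_k$ is the graph of some $h_k$ with $\|h_k\|_{C^1}\to0$.

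Both $\chi_k$ and $\chi_{h_k}$ are constant on each component of $\mathbb T\setminus\Gamma_k$. These components have volumes bounded below, and $\|\chi_k-\chi_{h_k}\|_1\to0$. Hence $\chi_k=\chi_{h_k}$ for large $k$, a contradiction. ∎

**Lemma 4.2.** *There is $\sigma_0>0$ such that the following hold for $\|h\|_{C^1}\le\sigma_0$ and $\rho=\chi_h-\bar\chi(t)$.*

(a) $\frac14\|\nabla h\|^2-C\|h\|^2\le\Phi_t(\chi_h)\le C\|h\|_{H^1}^2$.

(b) *If $0<r<r_0$, $\|h\|_\infty\le r/2$ and $w\in L^2$, then*
$$\|h\|^2\le Cr\big(\|w\|^2+\|\nabla h\|^2\big)+Cr^{-1}\|w+\ell\rho\|_{-1}^2.$$

(c) *If $w\in H^1$ and $(\ell\cdot(\bar u+w),\chi_h,|\nabla\chi_h|)$ is a Gibbs–Thomson triple, then*
$$\Big|\int_{\Sigma_t}V\,\ell\cdot w\Big|\le C\big(\|w\|_{H^1}\|h\|^{1/2}+\|h\|+\|\nabla h\|^2\big),\tag{4.1}$$
$$\int\rho\,\ell\cdot w\ge\tfrac12\|\nabla h\|^2-C\|h\|^2-C\|w\|_{H^1}\|h\|_{H^1}^{3/2}.\tag{4.2}$$

**Proof.** (a) We have $P(\chi_h)=\int_{\Sigma_t}a(y,h,\nabla h)$, where
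$$a(y,z,\xi)=j(y,z)\sqrt{1+|(I+z\nabla\nu)^{-1}\xi|^2}=1+Hz+\tfrac12|\xi|^2+O(z^2+|z||\xi|^2+|\xi|^4).$$
By (1.2) and the Lipschitz continuity of $\bar u$, we have $(\ell\cdot\bar u)j=H+O(|z|)$. The linear terms in $\Phi_t$ cancel, and (a) follows.

(b) Take a cutoff $\zeta$ supported in $(-1,1)$ and equal to $1$ on $[-\frac12,\frac12]$. Put $\varphi=h(y)\zeta(z/r)$. Then
$$\int\rho\varphi\ge\tfrac12\|h\|^2,\qquad\|\varphi\|\le Cr^{1/2}\|h\|,\qquad\|\varphi\|_{H^1}\le C\big(r^{-1/2}\|h\|+r^{1/2}\|\nabla h\|\big).$$
Insert $\rho=\ell\cdot(w+\ell\rho)-\ell\cdot w$ in the first inequality and apply Young's inequality.

(c) Set $W=(\ell\cdot w)j$ and $W^h(y)=W(y,h(y))$. For $f\in C^1(\Sigma_t)$, use $X=f(y)\zeta(z/r_0)\nu(y)$ in (1.4). This field deforms the graph of $h$ into that of $h+\lambda f$, so
$$\int_{\Sigma_t}\big(\partial_\xi a\cdot\nabla f+\partial_za\,f\big)=\int_{\Sigma_t}\big(W^h+H+O(|h|)\big)f.$$
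Since $\partial_\xi a=\xi+O((|z|+|\xi|^2)|\xi|)$ and $\partial_za=H+O(|z|+|\xi|^2)$, we obtain
$$\Big|\int_{\Sigma_t}\big(W^hf-\nabla h\cdot\nabla f\big)\Big|\le C\int_{\Sigma_t}\big(|h|+|\nabla h|^2\big)\big(|f|+|\nabla h||\nabla f|\big).$$
Take $f=V$ and integrate by parts. Then take $f=h$, with $\sigma_0$ small. This gives
$$\Big|\int_{\Sigma_t}W^hV\Big|\le C\big(\|h\|+\|\nabla h\|^2\big),\qquad\int_{\Sigma_t}W^hh\ge\tfrac12\|\nabla h\|^2-C\|h\|^2.\tag{4.3}$$

For a.e. $y$ and all $z$ between $0$ and $h(y)$,
$$|W(y,z)-W^h(y)|\le|h(y)|^{1/2}\Psi(y),\qquad\Psi(y)^2:=\int_{-r_0/2}^{r_0/2}|\partial_zW|^2\,dz.$$
Moreover $\|\Psi\|\le C\|w\|_{H^1}$. Taking $z=0$ and using (4.3) proves (4.1).

Next, $\int\rho\,\ell\cdot w=\int_{\Sigma_t}\int_0^hW\,dz$. This differs from $\int_{\Sigma_t}W^hh$ by at most $C\|w\|_{H^1}\|h\|_3^{3/2}$. Since $\dim\Sigma_t\le6$, we have $\|h\|_3\le C\|h\|_{H^1}$, and (4.2) follows. ∎

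### 4.2. Lower bound on the relative energy

The next proposition shows that the classical phase is surrounded by an energy barrier, which persists under small $H^{-1}$ changes of the enthalpy.

**Proposition 4.3.** *There are $K\ge1$ and $c_0,\delta_0,\sigma_1>0$ with the following properties. Let $\chi\in\mathcal X$, $\varepsilon\in L^2$, $\rho=\chi-\bar\chi(t)$ and $w=\varepsilon-\ell\rho$. If $\|\rho\|_1\le\delta_0$, then*
$$\tfrac12\|w\|^2+\Phi_t(\chi)+K\|\varepsilon\|_{-1}^2\ge\tfrac14\|w\|^2+c_0\|\rho\|_1^2+\|\varepsilon\|_{-1}^2.\tag{4.4}$$
*If $\chi=\chi_h$ with $\|h\|_{C^1}\le\sigma_1$, then the left side is at least $\frac18(\|w\|^2+\|h\|_{H^1}^2)+\|\varepsilon\|_{-1}^2$.*

**Proof. Step 1.** Combine Lemma 4.2(a) with Lemma 4.2(b) for a small fixed $r$. We find $K_0>0$ and $\sigma_1\le\sigma_0$ such that
$$\tfrac14\|w\|^2+\Phi_t(\chi_h)+K_0\|\varepsilon\|_{-1}^2\ge\tfrac18\big(\|w\|^2+\|h\|_{H^1}^2\big),\qquad\|h\|_{C^1}\le\sigma_1.\tag{4.5}$$
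With $K=K_0+1$, this is the second assertion. Choose $c_0$ so that $c_0\|\rho\|_1^2\le\frac18\|h\|^2$ for all such graphs.

**Step 2.** Define
$$\mathcal N(\rho)=\min_\varepsilon\Big(\tfrac14\|\varepsilon-\ell\rho\|^2+K_0\|\varepsilon\|_{-1}^2\Big)=\sum_i\frac{K_0\ell_i^2}{\kappa_i}\int\rho\,\Big(1+\frac{4K_0}{\kappa_i}-\Delta\Big)^{-1}\rho,$$
$$G_t(\chi)=\Phi_t(\chi)+\mathcal N(\rho)-c_0\|\rho\|_1^2.$$
For (4.4) it suffices to show that $G_t\ge0$ in a ball around $\bar\chi(t)$ whose radius is independent of $t$. By (4.5), $G_t(\chi_h)\ge0$ whenever $\|h\|_{C^1}\le\sigma_1$.

The resolvents in $\mathcal N$ are bounded on $L^\infty$. Hence $G_t-P$ is Lipschitz on $\mathcal X$, uniformly in $t$. If $X$ is a smooth extension of $\nu$ with $|X|\le1$, then
$$P(\chi)\ge\int\chi\operatorname{div}X=P(\bar\chi(t))+\int\rho\operatorname{div}X.$$
Therefore $G_t(\chi)\ge-C_0\|\rho\|_1$ on all of $\mathcal X$, for some constant $C_0$.

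**Step 3.** Suppose that $G_{t_k}(\chi_k)<0$ and $a_k:=\|\chi_k-\bar\chi(t_k)\|_1\to0$. Let $\chi_k'$ minimize
$$G_{t_k}(\chi)+2C_0\big(\|\chi-\bar\chi(t_k)\|_1-a_k\big)_+$$
over $\mathcal X$. The minimum is negative. Consequently
$$G_{t_k}(\chi_k')<0,\qquad\|\chi_k'-\bar\chi(t_k)\|_1\le2a_k,\qquad P(\chi_k')\le P(\bar\chi(t_k))+Ca_k.$$
Minimality also gives $P(\chi_k')\le P(\chi)+C\|\chi-\chi_k'\|_1$ for all $\chi\in\mathcal X$. Hence $|\nabla\chi_k'|$ has generalized mean curvature bounded by $C$.

By Lemma 4.1, for large $k$ the phase $\chi_k'$ is a graph of $C^1$ norm at most $\sigma_1$. This contradicts $G_{t_k}(\chi_k')<0$. ∎

### 4.3. Upper bound on the growth of the error

Fix a weak solution, not necessarily admissible. Put
$$w=u-\bar u,\qquad\rho=\chi-\bar\chi,\qquad\varepsilon=e-\bar e=w+\ell\rho,\qquad\bar E=F(\bar e,\bar\chi).$$
For $t\in[0,T]$ define
$$D=\|\varepsilon\|_{-1}^2,\qquad R=E-\bar E-\int\bar u\cdot\varepsilon,\qquad Z=R+KD.$$
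These functions are left-continuous, and $R(0)=R_0$. By (W2),
$$R=\tfrac12\|w\|^2+\Phi_t(\chi)+\big(\mu_t(\mathbb T)-P(\chi)\big),\qquad t\in J.\tag{4.6}$$
The last bracket is non-negative. So Proposition 4.3 gives
$$Z\ge\tfrac14\|w\|^2+c_0\|\rho\|_1^2+D\qquad\text{if }t\in J\text{ and }\|\rho\|_1\le\delta_0.\tag{4.7}$$

**Lemma 4.4.** *The function $D$ is absolutely continuous, with $D'=-2\int\nabla w:\nabla(1-\Delta)^{-1}\varepsilon$. The function $R(t)-\int_0^tg\,ds$ is non-increasing, where*
$$g=-\mathcal D(w)+\int_{\Sigma_t}V\,\ell\cdot w-\int\rho\,\ell\cdot\partial_t\bar u.$$

**Proof.** The first claim follows from $\partial_t\varepsilon=A\Delta w\in L^2H^{-1}$. For $\varphi\in H^1$, equations (1.1) and (1.3) give
$$\int\partial_t\bar u\cdot\varphi+\int_{\Sigma_t}V\,\ell\cdot\varphi=-\int\nabla\bar u:A\nabla\varphi.\tag{4.8}$$
Taking $\varphi=\bar u$ and using (1.2) yields $\bar E'=-\mathcal D(\bar u)$.

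Since $\bar u$ is Lipschitz in space-time, it is a legitimate test function, and
$$\frac d{dt}\int\bar u\cdot\varepsilon=\int\partial_t\bar u\cdot(w+\ell\rho)-\int\nabla\bar u:A\nabla w.$$
With (W3) we obtain, in the sense of measures,
$$R'\le-\mathcal D(w)-\int\nabla\bar u:A\nabla w-\int\partial_t\bar u\cdot w-\int\rho\,\ell\cdot\partial_t\bar u.$$
By (4.8) with $\varphi=w$, the right side equals $g$. ∎

For a constant $\Lambda\ge1$ set
$$Y=D+\Lambda Z_+^{3/2},\qquad\Upsilon=D'+\tfrac32\Lambda Z_+^{1/2}\,(g+KD').$$
The function $z\mapsto z_+^{3/2}$ is $C^1$ and non-decreasing. By Lemma 4.4 and the chain rule for $BV$ functions,
$$Y(t)\le Y(s)+\int_s^t\Upsilon,\qquad0\le s\le t\le T.\tag{4.9}$$

**Proposition 4.5.** *Let $q=6d-10$. There are $\Lambda\ge1$ and $y_0\in(0,1]$ such that, for a.e. $t$ with $\|\rho\|_1\le\delta_0$ and $Y\le y_0$,*
$$\Upsilon\le-cZ+C\big(1+\|w\|_q^q\big)Y.$$

**Proof.** By (4.7) we have $0\le D\le Z\le y_0^{2/3}\le1$ and $\|w\|^2\le4Z$. Write
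$$\Upsilon=\alpha D'+\tfrac32\Lambda Z^{1/2}g,\qquad\alpha=1+\tfrac32\Lambda KZ^{1/2}.$$
We will choose $y_0$ after $\Lambda$, small enough that $\alpha\le2$. Lemma 4.4 and the trace theorem on $\Sigma_t$ give the rough bounds
$$g\le-\tfrac12\|\nabla w\|^2+C,\qquad|D'|\le C\|\nabla w\|Z^{1/2},\tag{4.10}$$
with $C$ independent of $\Lambda$. We distinguish three cases.

**Step 1: large dissipation.** By (4.10) there is $M$, independent of $\Lambda\ge1$, such that $\|\nabla w\|\ge M$ implies
$$\Upsilon\le Z^{1/2}\big(2C\|\nabla w\|-\tfrac38\|\nabla w\|^2\big)\le-Z^{1/2}\le-Z.$$

**Step 2: large $L^p$ norm.** Suppose that $\|\nabla w\|<M$ and $\|w\|_p\ge1$. Then $\Upsilon+Z\le C(\Lambda)$ by (4.10). Since $3p=4+q$, Hölder's inequality gives
$$1\le\|w\|_p^{3p}\le\|w\|^4\|w\|_q^q\le16Z^2\|w\|_q^q\le16Y\|w\|_q^q.$$
The claim follows in this case.

**Step 3: the remaining times.** Now $\|\nabla w\|<M$ and $\|w\|_p<1$. By (4.6) and (4.7),
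$$\|\rho\|_1\le CZ^{1/2},\qquad\mu_t(\mathbb T)\le P(\bar\chi)+CZ^{1/2}.$$
Lemma 2.3 bounds $\|H_{\mu_t}\|_{L^d(\mu_t)}$. Given $\sigma\le\sigma_1$, Lemma 4.1 then shows that, if $y_0$ is small enough, $\chi=\chi_h$ and $\mu_t=|\nabla\chi_h|$ with $\|h\|_{C^1}\le\sigma$.

Put $Q=\|w\|^2+\|h\|_{H^1}^2$. Proposition 4.3 and Lemma 4.2(a) give
$$\tfrac18Q+D\le Z\le C(Q+D).$$
By Lemma 4.4 and (4.2),
$$D'=-2\|w\|^2-2\int\rho\,\ell\cdot w+2\int w\cdot(1-\Delta)^{-1}\varepsilon\le-Q+C\big(\|h\|^2+D\big)+C\big(\|\nabla w\|+Z^{1/2}\big)Z^{3/4}.$$
Apply Young's inequality to $\|\nabla w\|Z^{3/4}=(Z^{1/4}\|\nabla w\|)\,Z^{1/2}$. Estimate $g$ by means of (4.1) and $\|\rho\|_1\le C\|h\|$. We obtain
$$D'\le-c_1Z+C_1\big(\|h\|^2+D+Z^{5/4}+Z^{1/2}\|\nabla w\|^2\big),\tag{4.11}$$
$$g\le-\tfrac12\|\nabla w\|^2+C_1\big(\|h\|+Z\big),\tag{4.12}$$
where $c_1$ and $C_1$ do not depend on $\Lambda$, $\sigma$ or $y_0$.

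Choose $\Lambda=\max(1,3C_1)$. In $\Upsilon$, the dissipation in (4.12) then absorbs the last term of (4.11). The linear error in (4.12) contributes a multiple of $Z^{1/2}\|h\|$, to which we apply Young's inequality. This leaves
$$\Upsilon\le-\tfrac34c_1Z+C_2\big(\|h\|^2+D+Z^{5/4}\big).$$

By Lemma 4.2(b), $\|h\|^2\le C_3(rZ+D/r)$ provided $\sigma\le r/2$. First choose $r<r_0$ with $C_2C_3r\le c_1/4$. Next take $\sigma=\min(\sigma_1,r/2)$. Finally take $y_0$ small enough for the earlier requirements and for $C_2Z^{1/4}\le c_1/4$. Then $\Upsilon\le-\frac14c_1Z+CD$. ∎

### 4.4. Conclusion of the proof

**Proof of Theorem 1.2(b)–(e).** Decrease $y_0$ so that $y_0^{2/3}<c_0\delta_0^2/4$. Consider a weak solution with $\|u_0\|_\infty\le N$, $\|\chi_0-\bar\chi(0)\|_1\le\delta_0$ and $Y(0)\le y_0$. Since $\partial_t\varepsilon=A\Delta(\varepsilon-\ell\rho)$, fact (F5) gives $\int_0^T\|w\|_q^q\,dt\le C(N)$.

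**Step 1.** Let $t_*$ be the supremum of all $t\le T$ such that $Y\le y_0$ on $[0,t]$ and $\|\rho\|_1\le\delta_0$ on $J\cap(0,t)$. By (4.9), Proposition 4.5 and Gronwall's lemma,
$$Y(t)+c\int_0^tZ\,ds\le C_*Y(0),\qquad t\le t_*,\tag{4.13}$$
with $C_*=C_*(N)$. From now on assume that $C_*Y(0)\le y_0/2$.

**Step 2.** Suppose that $t_*<T$. Let $\chi'\in\mathcal S_{t_*}$ and $\rho'=\chi'-\bar\chi(t_*)$. Expanding the square, we have at time $t_*$
$$\tfrac12\|\varepsilon-\ell\rho'\|^2+\Phi_{t_*}(\chi')=F(e,\chi')-\bar E-\int\bar u\cdot\varepsilon\le R.$$
By Proposition 4.3,
$$\|\rho'\|_1\le\delta_0\quad\Longrightarrow\quad c_0\|\rho'\|_1^2\le Z(t_*)<c_0\delta_0^2/4.\tag{4.14}$$
So no element of $\mathcal S_{t_*}$ is at a distance in $[\delta_0/2,\delta_0]$ from $\bar\chi(t_*)$.

The set $\mathcal C_{t_*}$ contains a point within distance $\delta_0$ of $\bar\chi(t_*)$. Indeed, take $\chi_0$ if $t_*=0$, and a cluster point from the left otherwise. By (4.14), this point is within distance $\delta_0/2$.

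Suppose that all of $\mathcal C_{t_*}$ were within distance $\delta_0/2$. By compactness, $\|\rho(s)\|_1<\delta_0$ for $s\in J$ slightly larger than $t_*$. By (4.9) and (4.13), also $Y<y_0$ slightly beyond $t_*$. This contradicts the definition of $t_*$.

Hence $\mathcal C_{t_*}$ also contains a point at distance greater than $\delta_0$. By (4.14), the two points lie in different components of $\mathcal S_{t_*}$.

**Step 3.** For an admissible solution, Step 2 forces $t_*=T$. Since $Y(0)\le C(D(0)+|R_0|^{3/2})$, the smallness conditions above hold when $\delta$ is small. Then (4.13) and (4.7) prove (c).

If the data are those of the classical solution, then $Y(0)=0$, so $Y=0$ on $[0,t_*]$. By (4.7) and (4.6), we have $w=0$, $\rho=0$ and $\mu_t=|\nabla\bar\chi(t)|$ on $J\cap(0,t_*)$. This proves (b). It also proves (d), because (4.14) with $Z(t_*)\le0$ identifies the nearer point in Step 2 as $\bar\chi(t_*)$.

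**Step 4.** For (e), take any subsequential limit as in Section 3. By (b) and left-continuity, $e=\bar e$ and $E=\bar E$ on $[0,T]$. The computation of Step 2, with $\varepsilon=0$ and $R=0$, shows that $\bar\chi(t)$ is an isolated point of $\mathcal S_t$.

By Proposition 3.1, the connected set $\mathcal G_t\subset\mathcal S_t$ contains $\bar\chi(t)$. Hence $\mathcal G_t=\{\bar\chi(t)\}$ for all $t\le T$. Kuratowski convergence and the compactness of $\mathcal X_0$ now give $\chi^k\to\bar\chi$ in $L^1$, uniformly on $[0,T]$. The limit does not depend on the subsequence, so the whole family converges. ∎
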